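\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
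\newcommand{\fk}{\mathfrak k}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\latt}[1]{\langle #1\rangle}
\newcommand{\abs}[1]{\lvert #1\rvert}

\begin{document}

\title{Superrigidity for the complements of reflective divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gritsenko and Nikulin conjectured that only finitely many lattices of signature $(2,n)$ have a reflective modular form. We prove a non-abelian form of this finiteness. For every $N$, and for all but finitely many lattices with $n\geq 3$ up to scaling, Margulis superrigidity holds for the $N$-dimensional representations of the fundamental group of the complement of the reflective divisor. Outside one finite set of lattices, all semisimple representations of this group are rigid and integral. Both results follow from an explicit theorem on the complement of an arbitrary divisor of small degree in an orthogonal modular variety.
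\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be an even lattice of signature $(2,n)$ with $n\geq 3$, let $\cD$ be its symmetric domain of type IV, and let $\cH_M\subset\cD$ be the union of the mirrors of the reflections in $\Orth^+(M)$. A non-constant modular form is reflective if it has no zeros outside $\cH_M$. The Igusa form of weight $10$ and the Borcherds form $\Phi_{12}$ \cite{Bor95} are the basic examples. Such forms occur as denominators of Lorentzian Kac--Moody algebras and as discriminants of moduli spaces of K3 surfaces.

Gritsenko and Nikulin \cite{GN98} conjectured that, up to scaling, only finitely many lattices have a reflective modular form. Scheithauer \cite{Sch06} obtained classification results in singular weight, and Wang \cite{Wan19} used Jacobi forms to classify the $2$-reflective lattices $2U\oplus L(-1)$ for which $L$ has $2$-roots. Finiteness was proved by Ma \cite{Ma18} for $n\geq4$ when the ratio of the multiplicities to the weight is bounded, by Wang \cite{Wan23} for lattices containing $2U$, and by Li and Wang \cite{LW26} for $n\geq 3$ and bounded multiplicities.

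A reflective form is an abelian object: the monodromy of its logarithm is a homomorphism from $\pi_1(\cD\setminus\cH_M)$ to $\ZZ$. Moduli theory calls for a non-abelian statement. Period maps identify many moduli spaces of smooth varieties with complements of mirrors, and every family over such a space gives a linear representation of its fundamental group. In this paper we determine these representations.

Let $\Gamma<\Orth^+(M)$ be a subgroup of finite index and let $\cH\subset\cD$ be any $\Gamma$-invariant closed analytic hypersurface. The orbifold fundamental group $\Pi$ of $\Gamma\backslash(\cD\setminus\cH)$ is an extension
\[
1\longrightarrow K\longrightarrow \Pi\longrightarrow\Gamma\longrightarrow 1,\qquad K=\pi_1(\cD\setminus\cH).
\]
For $\Gamma=\Orth^+(M)$ and $\cH=\cH_M$ we write $\Pi_M$. This is the analogue of the braid group of a finite reflection group. A suitable finite index subgroup of $\Gamma$ lifts to $\Spin(M\otimes\QQ)$. We call a complex representation of $\Pi$ \emph{standard} if, on a subgroup of finite index, it is the pull-back of an algebraic representation of $\Spin(M\otimes\CC)$ under such a lift. Margulis' superrigidity theorem \cite[Chapter VIII]{Mar91} says that every representation is standard when $\cH=\emptyset$. This can fail once mirrors are removed. For example, the complement of the zeros of the Igusa form in the Siegel threefold of level $2$ is the moduli space of six ordered points on $\PP^1$, whose fundamental group maps onto a non-abelian free group. Our main result shows that such examples are exceptional.

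\begin{theorem}\label{th:main}
Let $N\geq1$. Up to scaling, there are only finitely many lattices $M$ of signature $(2,n)$, for all $n\geq3$ together, such that $\Pi_M$ has a non-standard representation of dimension at most $N$.
\end{theorem}

The only property of $\cH_M$ that we use is that it is small. Let $\Gamma$ be neat, put $X=\Gamma\backslash\cD$ and $B=\Gamma\backslash\cH$, and let $\lambda$ be the line bundle of modular forms of weight $1$ with its Petersson metric. The \emph{degree} of $\cH$ is
\[
\delta(\cH)=\int_B c_1(\lambda)^{n-1}\Big/\int_X c_1(\lambda)^n.
\]
It does not depend on $\Gamma$. If a modular form of weight $k$ has simple zeros, then its divisor has degree $k$.

\begin{theorem}\label{th:small}
Let $\Gamma$ be neat and let $\cH$ be a $\Gamma$-invariant hypersurface with $\delta(\cH)<1/200$.
\begin{itemize}
\item[(a)] No non-constant meromorphic modular form for a finite index subgroup of $\Gamma$ has all its zeros and poles on $\cH$.
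\item[(b)] Every finite index subgroup of $\Pi$ has finite abelianization. Every linear representation of $\Pi$ over a non-archimedean local field is bounded, and every linear representation in positive characteristic has finite image.
\item[(c)] In each dimension, $\Pi$ has finitely many semisimple complex representations up to isomorphism. Each is defined over the algebraic integers and is a direct summand of a polarizable $\ZZ$-variation of Hodge structure.
\item[(d)] If moreover $\delta(\cH)<1/(2N^6)$, then every representation $\Pi\to\GL_N(\CC)$ is standard.
\end{itemize}
\end{theorem}

Here $\cH$ need not be a Heegner divisor, and there is no condition on its singularities or on the local monodromy. Parts (a), (b) and (c) do not involve $N$.

\begin{corollary}\label{cor:uniform}
For all but finitely many lattices $M$ up to scaling, statements {\rm (a), (b)} and {\rm (c)} hold for $\cH_M$ and every neat $\Gamma$. In particular, only finitely many lattices up to scaling have a reflective modular form, even if poles and arbitrary multiplicities are allowed.
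\end{corollary}

The proof takes place on the bundle $\cQ$ of null tangent directions of $X$, which has two foliations by discs. Mok \cite{Mok87} integrated along one of them to prove metric rigidity. We show that poles along $\cH$ change this integral by at most $\delta(\cH)$, whatever the size of the form being integrated. A scaling argument turns this estimate into an exact vanishing theorem, which gives (a), (b) and (c). The leaves of the other foliation are the null lines. If the Harder--Narasimhan slopes of a flat bundle on $\cQ$ have a gap larger than $\delta(\cH)$, then the corresponding subsheaf is constant along null lines. It then depends rationally on the line, and so it has no monodromy around $\cH$. If there is no such gap, then the Hodge bundles have small degree and the vanishing theorem applies again. This gives (d).

Several ingredients come from earlier work. Rigidity and integrality were deduced from the vanishing of symmetric differentials by Klingler \cite{Kli13}, and by He, Liu and Mok \cite{HLM24} for compact quotients of higher rank. Degrees along a foliation were applied to representations of lattices by Koziarz and Maubon \cite{KM17}. The use of a slope gap to kill a second fundamental form is familiar from the theory of foliations \cite{BM16}. Toledo \cite{Tol93} used complements of smooth totally geodesic divisors in type IV quotients to construct fundamental groups that are not residually finite.

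In \S\ref{sec:prelim} we describe the geometry of $X$ and $\cQ$. The vanishing theorem is proved in \S\ref{sec:bound}, rigidity and integrality in \S\ref{sec:rigid}, and superrigidity in \S\ref{sec:super}. In \S\ref{sec:app} we return to reflective divisors and to K3 surfaces, and \S\ref{sec:open} lists what remains open.

\section{Modular varieties and null directions}\label{sec:prelim}
Until the end of \S\ref{sec:super} the group $\Gamma$ is neat, $\delta=\delta(\cH)$ and $X^\circ=X\setminus B$, so that $\Pi=\pi_1(X^\circ)$. The boundary of the Baily--Borel compactification $X^*$ has dimension at most $1$. Hence $B$ and all meromorphic modular forms are algebraic.

\subsection{Curvature}
We give $X$ the K\"ahler form $\omega=2\pi c_1(\lambda)$. On $\cD$ the bundle $\lambda$ is the tautological line in $M\otimes\CC$, and the tangent bundle is $\Hom(\lambda,\lambda^\perp/\lambda)$. Each fibre of $\lambda^\perp/\lambda$ is the complexification of a definite real space. An orthonormal basis of this space and a unit vector of $\lambda$ give a unitary tangent frame $e_1,\dots,e_n$. Such frames are preserved by parallel transport, and all indices below refer to them. The curvature acts on $(1,0)$-forms by
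\begin{equation}\label{eq:curv}
([\nabla_i,\nabla_{\bar j}]\alpha)_k=\delta_{ij}\alpha_k+\delta_{jk}\alpha_i-\delta_{ik}\alpha_j .
\end{equation}
We put $\Delta=\sum_j\nabla_j\nabla_{\bar j}$ and write $R_{u\bar u}=[\nabla_u,\nabla_{\bar u}]$ for the curvature of a Hermitian holomorphic bundle. Thus $R_{u\bar u}=\abs{u}^2$ on $\lambda$. Functions are always integrated against the invariant probability measure. The next lemma is a Bochner argument of Matsushima type.

\begin{lemma}\label{lem:gap}
Every real $f\in W^{1,2}(X)$ satisfies $(n-2)\int (f-\int f)^2\leq\int\abs{\partial f}^2$.
\end{lemma}

\begin{proof}
Let $f\in C_c^\infty(X)$ and $\alpha=\partial f$. We integrate by parts twice and use \eqref{eq:curv} with $k=i$:
\[
0\leq\int\Big|\sum_i\nabla_i\alpha_i\Big|^2=\int\sum_{i,j}\nabla_{\bar j}\alpha_i\,\overline{\nabla_{\bar i}\alpha_j}-(n-2)\int\abs{\alpha}^2 .
\]
The first term on the right is at most $\int\sum\abs{\nabla_{\bar j}\alpha_i}^2=\int(\Delta f)^2$. Since $X$ is complete, $\Delta$ is essentially self-adjoint. Therefore the spectrum of $-\Delta$ lies in $\{0\}\cup[n-2,\infty)$, and its kernel consists of the constants.
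\end{proof}

\subsection{The two foliations}
A tangent vector $v$ is \emph{null} if $\sum v_i^2=0$. Let $\cQ\to X$ be the bundle of null directions. We represent its points by pairs $(x,v)$ with $\abs v=1$, and we let $w$ be the null vector with $w_i=\bar v_i$. In a suitable frame $v=(e_1+ie_2)/\sqrt2$. The positive plane of $x$ and the real vectors defining $e_1,e_2$ span a subspace of signature $(2,2)$. It gives a totally geodesic $\HH\times\HH\subset\cD$ through $x$, whose first and second factors are tangent to $v$ and $w$. We lift it to $\cQ$ by the direction $\partial/\partial\tau_1$ and obtain two foliations.

\begin{itemize}
\item The curves $\HH\times\{\tau_2\}$ are the \emph{null lines}. They are the sets $\PP(P)\cap\cD$ for isotropic planes $P\subset M\otimes\CC$. In a tube realization $\cD\subset\CC^n$ they lie on the affine lines with null direction.
\item The curves $\{\tau_1\}\times\HH$ are the \emph{Mok leaves}. Along such a leaf, $v$ extends to a parallel holomorphic unit vector field.
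\end{itemize}

Let $\Delta'=\nabla_w\nabla_{\bar w}$ be the Laplacian along the Mok leaves. On $\Gamma\backslash\SO^+(M\otimes\RR)$ it is a sum of squares of invariant vector fields, so it is formally self-adjoint. We write $\EE$ for the average over a fibre of $\cQ\to X$. Then $\EE\,\Delta' f=\frac1n\Delta f$ for a function $f$ on $X$.

\begin{lemma}\label{lem:moments}
Let $A=(A_{ji})$ and $\ell=(\ell_i)$ be tensors with values in Hermitian spaces, and put $C=\min(n,9)$. Then
\[
\EE\abs{A(w,v)}^2\geq\frac{(1-2/n)\abs A^2+\abs{\tr A}^2}{(n+2)(n-1)},\qquad
\EE\big(\abs{A(w,v)}^2\abs{\ell(v)}^2\big)\leq\frac Cn\,\abs\ell^2\,\EE\abs{A(w,v)}^2 .
\]
\end{lemma}

\begin{proof}
The tensor $v^{\otimes m}$ is symmetric and traceless. By Schur's lemma, $\EE(v^{\otimes m}\otimes\bar v^{\otimes m})$ is the projector onto the traceless symmetric tensors divided by their dimension $d_m$. For $m=2$ this reads
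\[
\EE(v_iv_j\bar v_k\bar v_l)=\frac{\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\frac2n\delta_{ij}\delta_{kl}}{(n+2)(n-1)},
\]
which gives the first inequality. The second is trivial for $n\leq 9$. In general $d_3=(n-1)n(n+4)/6$, and the traceless part of a symmetric tensor $S_{ijk}$ is
\[
S_{ijk}-\frac1{n+2}\sum_l(\delta_{ij}S_{llk}+\delta_{ik}S_{llj}+\delta_{jk}S_{lli}).
\]
So the left side of the second inequality is a combination of complete contractions of $A\otimes\ell$ with its conjugate, and the absolute values of the coefficients add up to $(1+\frac3{n+2})/d_3$. Each contraction is bounded by $\max(\abs A^2,\abs{\tr A}^2)\abs\ell^2$. By the first inequality, the second holds with the constant $6n(n+5)/((n+4)(n-2))$, which is less than $9$ for $n\geq9$.
\end{proof}

\subsection{Compactifications}\label{sec:hodge}
A finite index subgroup $\Pi'<\Pi$ defines a finite \'etale cover $Y^\circ\to X^\circ$. We extend it to a morphism $p:Y\to X^*$, where $Y$ is smooth and projective and $\Sigma=Y\setminus Y^\circ$ has simple normal crossings. In a chart where $\Sigma=\{z_1\cdots z_l=0\}$ we put $\Lambda=1+\sum_{i\leq l}\log^2\abs{z_i}$. We use the following facts.

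\begin{itemize}
\item[(H1)] A local system $V$ on $Y^\circ$ with unipotent local monodromy has a canonical extension $\cV$ to $Y$, with a logarithmic connection. The rational Chern classes of $\cV$ vanish \cite[Appendix B]{EV86}.
\item[(H2)] Let $V$ be a complex variation of Hodge structure that is a summand of a polarizable integral one. Its local monodromy is quasi-unipotent. If it is unipotent, then the Hodge filtration extends by subbundles of $\cV$, the Hodge metric and its inverse are locally bounded by powers of $\Lambda$, and the Chern forms of the Hodge bundles compute their intersection numbers \cite{Sch73,CKS86,Kol87}. The smallest non-zero Hodge subbundle is then nef \cite{Kaw81}.
\end{itemize}

The variation $M\otimes\CC$ has unipotent local monodromy because $\Gamma$ is neat. The resulting extension of $\lambda$ is the pull-back of the ample class $\lambda$ on $X^*$ \cite{Mum77}. Applying (H2) also on a resolution of the closure $\overline B\subset X^*$, we get $\delta=(\overline B\cdot\lambda^{n-1})/\lambda^n$.

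\section{A lower bound for the degree of the poles}\label{sec:bound}
In this section $X'\subset X^\circ$ is a dense Zariski open subset and $h$ denotes a reduced local equation of $B$ in $X$.

\begin{definition}
A smooth function $y\geq0$ on $X'$, or on $\cQ|_{X'}$, is \emph{tame} if $\abs h^2y$ is bounded locally over $X$ and $\log(1+y)$ is integrable.
\end{definition}

\begin{lemma}\label{lem:leaf}
Let $y$ be tame and suppose that $\Phi=\Delta'\log(1+y)\geq0$ on $\cQ|_{X'}$. Then $\int\Phi\leq\delta$.
\end{lemma}

\begin{proof}
Put $u=\log(1+y)$. The function $u+\log\abs h^2$ is locally bounded above. On almost every Mok leaf it is subharmonic outside a discrete set, so it extends to a subharmonic function. Therefore $\Delta'u+\nu\geq\Phi$ as distributions on $\cQ$, where $\nu=\Delta'\log\abs h^2$ is a globally defined positive measure. Its fibre average is $\frac1n\Delta\log\abs h^2$, and the Poincar\'e--Lelong formula gives
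\[
\tfrac1n\Delta\log\abs h^2\cdot\omega^n=2\pi[B]\wedge\omega^{n-1}.
\]
Thus $\nu$ has mass $\delta$. Convolving the characteristic functions of a compact exhaustion with a fixed bump function on the group, we get $\chi_j\in C_c^\infty(\cQ)$ with $0\leq\chi_j\leq1$, eventually equal to $1$ on each compact set, and with $\Delta'\chi_j$ uniformly bounded. Now $\int\chi_j\Phi\leq\delta+\int u\,\Delta'\chi_j$, and the last integral tends to $0$ because $u$ is integrable.
\end{proof}

We apply this to $y=\abs s^2$, where $s$ is a section of a Hermitian bundle that is holomorphic along the Mok leaves and satisfies $\latt{R_{w\bar w}s,s}\leq0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:FS}
\Delta'\log(1+\abs s^2)\geq\frac{\abs{\nabla_ws}^2}{(1+\abs s^2)^2}-\frac{\latt{R_{w\bar w}s,s}}{1+\abs s^2}.
\end{equation}
The bound in Lemma \ref{lem:leaf} is the same for all constant multiples of $s$. The next proof rests on this fact.

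\begin{proposition}\label{prop:key}
Let $\cE$ be a Hermitian holomorphic bundle on $X'$ with curvature $R$. Let $\alpha$ be a smooth $\cE$-valued $(1,0)$-form on $X'$, non-zero almost everywhere, such that
\begin{itemize}
\item[(i)] $\abs\alpha^2$ is tame;
\item[(ii)] $\nabla_{\bar j}\alpha_i=\delta_{ij}e$ for a parallel section $e$ of $\cE$, possibly zero;
\item[(iii)] $\latt{R_{w\bar w}\alpha(v),\alpha(v)}\leq0$ on $\cQ|_{X'}$, and $\sum_{i,j}\latt{R_{j\bar j}\alpha_i,\alpha_i}\geq-\sigma\abs\alpha^2$ for an integrable function $\sigma\geq0$.
\end{itemize}
Then $140\,\delta+\frac1n\int\sigma\geq1$.
\end{proposition}

\begin{proof}
Put $a=\abs\alpha^2$ and $f=a/(1+a)$. We multiply $\alpha$ and $e$ by a constant so that $\int f=1/2$. Let $A_{ji}=\nabla_j\alpha_i$ and
\[
I=\int\frac{\abs A^2}{(1+a)^2}.
\]

\smallskip\noindent\textbf{(1) An upper bound for $I$.}
By (ii) we have $\nabla_{\bar w}(\alpha(v))=\sum v_i^2\,e=0$, so $\alpha(v)$ is holomorphic along the Mok leaves. Let $y=\frac nC\abs{\alpha(v)}^2$. Lemma \ref{lem:leaf} and \eqref{eq:FS} give
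\[
\frac nC\int\EE\,\frac{\abs{A(w,v)}^2}{(1+y)^2}\leq\delta.
\]
By Lemma \ref{lem:moments}, the mean of $y$ on a fibre with respect to the weight $\abs{A(w,v)}^2$ is at most $a$. Since $(1+y)^{-2}$ is convex and decreasing, Jensen's inequality allows us to replace $y$ by $a$. The first inequality of Lemma \ref{lem:moments} then yields
\begin{equation}\label{eq:upper}
I\leq\frac{C(n+2)(n-1)}{n-2}\,\delta .
\end{equation}

\smallskip\noindent\textbf{(2) A bound for $e$.}
The manifold $X$ is complete of finite volume, and proper analytic subsets have capacity zero. Hence there are $\psi_j\in C_c^\infty(X')$ with $0\leq\psi_j\leq1$, $\psi_j\to1$ and $\int\abs{d\psi_j}^2\to0$. They justify the integrations by parts below. We have $\abs{\partial a}\leq\sqrt a\,(\abs A+\abs e)$. Integrating the divergence of the bounded form $\latt{\alpha,e}/(1+a)$, we obtain
\[
\frac n2\abs e^2=\int\frac{n\abs e^2}{1+a}\leq\abs e\int\frac{a(\abs A+\abs e)}{(1+a)^2}\leq\abs e\Big(\sqrt{I/2}+\frac{\abs e}4\Big),
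\]
where we used $\int f^2\leq 1/2$. Therefore
\[
J:=\int\frac{\abs e^2}{(1+a)^2}\leq\frac{\abs e^2}2\leq\frac{4I}{(2n-1)^2}.
\]
In particular $nJ\leq I$ and $\sqrt J\leq\frac25\sqrt I$.

\smallskip\noindent\textbf{(3) A lower bound for $I$.}
Since $\abs{\partial f}\leq(\abs A+\abs e)/(2(1+a))$, we have $f\in W^{1,2}(X)$ and $\int\abs{\partial f}^2\leq\frac14(\sqrt I+\sqrt J)^2\leq I/2$. Lemma \ref{lem:gap} gives
\[
\int\Big(f-\frac12\Big)^2\leq\frac I{2(n-2)}.
\]
By \eqref{eq:curv}, (ii) and (iii) we have $\Delta a\leq\abs A^2+n\abs e^2-na+\sigma a$, so
\[
\Delta f\leq\frac{\Delta a}{(1+a)^2}\leq\frac{\abs A^2+n\abs e^2}{(1+a)^2}-nf(1-f)+\frac\sigma4 .
\]
As $\int\psi_j\Delta f\to0$, it follows that $n\int f(1-f)\leq2I+\frac14\int\sigma$. We add the two estimates, using $f(1-f)+(f-\frac12)^2=\frac14$, and insert \eqref{eq:upper}:
\[
1\leq\frac{2(5n-8)}{n(n-2)}\,I+\frac1n\int\sigma\leq2c_n\delta+\frac1n\int\sigma,\qquad c_n=\frac{C(n+2)(n-1)(5n-8)}{n(n-2)^2}.
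\]
Finally $c_3=70$, $c_n<67$ for $4\leq n\leq9$, and $c_n$ decreases for $n\geq9$.
\end{proof}

A \emph{multivalued logarithmic form} on $Y^\circ$ is a finitely multivalued holomorphic $1$-form on a dense Zariski open subset, whose branches have bounded coefficients in local frames of $\Omega^1_Y(\log\Sigma)$ near every point of $Y$.

\begin{lemma}\label{lem:tame}
Let $\eta$ be a multivalued logarithmic form on $Y^\circ$. The sum of $\abs\eta^2$ over all branches and all sheets of $Y^\circ\to X^\circ$ is tame.
\end{lemma}

\begin{proof}
Over a general point of $B$ the map $p$ is finite and has the form $h=\zeta^m$ in the transversal direction. Thus the coefficients of $h\eta$ in a local frame of $\Omega_X^1$ are locally bounded outside an analytic subset of codimension $2$ in $X$. Their elementary symmetric functions extend holomorphically, so the coefficients are locally bounded everywhere.

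For integrability we only use that the coefficients of $\eta$ in logarithmic frames are bounded by a power of $\Lambda$. Let $\omega_P$ be the Poincar\'e metric of a chart of $(Y,\Sigma)$. By the Schwarz lemma $p^*\omega=O(\omega_P)$. Hence, for some $k$,
\[
\abs\eta^2\omega^n=n\,i\eta\wedge\bar\eta\wedge\omega^{n-1}=O(\Lambda^k\omega_P^n).
\]
Both $1$ and $\log\Lambda$ are locally integrable for $\omega_P^n$. The claim follows from $\log(1+\abs\eta^2)\leq\abs\eta^2\Lambda^{-k}+k\log\Lambda$.
\end{proof}

\begin{corollary}\label{cor:noforms}
If $\delta<1/140$, then every multivalued logarithmic form on every $Y^\circ$ is zero.
\end{corollary}

\begin{proof}
The branches on all sheets make up a holomorphic $1$-form on some $X'$ with values in a flat permutation bundle. Apply Proposition \ref{prop:key} with $e=0$ and $\sigma=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:small} {\rm (a)}]
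Let $F$ be such a form, of weight $k$. After shrinking $\Gamma$, which has finite abelianization, and taking a power of $F$, we may assume that $F$ is a rational section of $\lambda^k$. The form $\alpha=\partial\log\|F\|^2$ is real analytic on $X^\circ$ and satisfies $\nabla_{\bar j}\alpha_i=-k\delta_{ij}$. It is non-zero because $F$ is not constant. Clearly $h\alpha$ is locally bounded on $X$.

On $Y$ we can write $F$ locally as a unit times a monomial times $Z^k$, where $Z$ is a frame of $\lambda$. The form $\partial\log\|Z\|^2=(\nabla Z,\overline Z)/(Z,\overline Z)$, with $\nabla$ the flat connection, is bounded in logarithmic frames by a power of $\Lambda$, by (H2). So $\abs\alpha^2$ is tame by the proof of Lemma \ref{lem:tame}. Proposition \ref{prop:key} gives $\delta\geq1/140$, a contradiction.
\end{proof}

\section{Rigidity and integrality}\label{sec:rigid}
We need three known results on local systems on a smooth quasi-projective variety $Y^\circ=Y\setminus\Sigma$.

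\begin{theorem}\label{th:known}
\leavevmode
\begin{enumerate}
\item Let $G$ be a connected semisimple group over a non-archimedean local field $k$. If $\pi_1(Y^\circ)\to G(k)$ is Zariski dense and unbounded, then $Y^\circ$ has a non-zero multivalued logarithmic form.
\item Every representation $\pi_1(Y^\circ)\to\GL_N(\CC)$ can be deformed to the monodromy of a polarizable complex variation of Hodge structure. Such a monodromy representation is semisimple.
\item Let $V$ be a local system of projective modules over the integers of a number field. If all its complex embeddings underlie polarizable complex variations of Hodge structure, then they are summands of a polarizable $\ZZ$-variation.
\end{enumerate}
\end{theorem}

Part (1) is due to Brotbek, Daskalopoulos, Deng and Mese \cite[Theorem A and \S5]{BDDM22}; see also \cite[Theorem C]{DM24}. The form is the $(1,0)$-derivative of a pluriharmonic map to the building, and its elementary symmetric functions are logarithmic symmetric differentials. Part (2) is due to Mochizuki \cite[Theorem 10.5]{Moc06}, and (3) is \cite[Lemma 8.3]{CS08}.

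\begin{proof}[Proof of Theorem \ref{th:small} {\rm (b)}]
If $\Pi'$ has infinite abelianization, then $H^0(Y,\Omega_Y^1(\log\Sigma))\neq0$ by \cite{Del71}. This contradicts Corollary \ref{cor:noforms}.

Suppose that $\rho:\Pi\to\GL_N(k)$ is unbounded. Since $\Pi$ is finitely generated, its semisimplification is unbounded too. After a finite extension of $k$ we may thus assume that $\rho$ is absolutely semisimple. For a suitable $\Pi'$ of finite index, the Zariski closure of $\rho(\Pi')$ is connected and reductive. It is semisimple because $\Pi'$ has finite abelianization. Now Theorem \ref{th:known} (1) contradicts Corollary \ref{cor:noforms}.

An infinite finitely generated linear group has an element of infinite order. In positive characteristic this element has a transcendental eigenvalue. By \cite[Lemma 4.1]{Tit72} the group becomes unbounded over some local field. So it is not a quotient of $\Pi$.
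\end{proof}

\begin{proof}[Proof of Theorem \ref{th:small} {\rm (c)}]
By (b), a representation of $\Pi$ over a number field is bounded at every finite place, so it preserves a lattice. For $\gamma\in\Pi$, the function $\rho\mapsto\tr\rho(\gamma)$ therefore takes only integral values on $\Hom(\Pi,\GL_N)(\overline\QQ)$. A non-constant function on an irreducible variety omits only finitely many values. Hence all traces are constant on each component. It follows that there are finitely many semisimple representations of dimension $N$, that they are integral, and that no deformation changes their characters. By Theorem \ref{th:known} (2) they all underlie complex variations of Hodge structure, and (3) finishes the proof.
\end{proof}

\section{Superrigidity}\label{sec:super}
In this section we prove Theorem \ref{th:small} (d). Let $\widetilde\cQ$ be the pull-back of $\cQ$ to the universal cover of $X^\circ$. The group $\Pi$ acts on it. For $\Pi'<\Pi$ we put $K'=K\cap\Pi'$.

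\subsection{Functions constant along null lines}

\begin{lemma}\label{lem:twistor}
A meromorphic function $\Psi$ on $\widetilde\cQ$ that is constant along the null lines is invariant under $K$. The same holds for meromorphic maps to a Grassmannian.
\end{lemma}

\begin{proof}
The second claim follows from the first by taking ratios of Pl\"ucker coordinates. Realize $\cD$ as a tube domain in $\CC^n$. Since $\cD$ is simply connected, $K$ is generated by the following elements $k$. Take a smooth point $b\in\cH$, a small ball $D$ around $b$, and a component $\widetilde D$ of the preimage of $D\setminus\cH$ in the universal cover. Then $k$ is a generator of the stabilizer of $\widetilde D$. By the identity theorem it suffices to show that $\Psi(kq)=\Psi(q)$ for all $q$ in a non-empty open set.

We take $q$ over $\widetilde D$ with image $(x,v)$, where $x$ is close to $b$ and the line $x+\CC v$ meets $\cH$ transversally near $b$. We may assume that $\Psi$ is holomorphic at $q$ and $kq$. A loop in this line lifts to a path from $q$ to $kq$. Choose a three-dimensional affine subspace $S\supset x+\CC v$ on which the quadratic form of $\CC^n$ is non-degenerate. It is an affine chart of a smooth quadric threefold. The lines on this quadric are parametrized by $\PP^3$, and those through $x$ form a line $\ell_x\subset\PP^3$.

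Let $\widetilde\cQ_S$ be the component through $q$ of the set of points of $\widetilde\cQ$ whose base point and direction lie in $S$. It contains $kq$. Sending a point to its null line defines a submersion $\kappa:\widetilde\cQ_S\to\PP^3$. Over a small ball around $x$ the fibres of $\kappa$ are connected. So there $\Psi$ descends to a meromorphic function on a connected neighbourhood of $\ell_x$. By Barth's theorem \cite{Bar68}, a meromorphic function on a connected neighbourhood of a line in $\PP^3$ is rational. Hence $\Psi$ is the pull-back of a rational function under $\kappa$ on all of $\widetilde\cQ_S$. Since $\kappa\circ k=\kappa$, we get $\Psi(kq)=\Psi(q)$.
\end{proof}

\subsection{Slopes of flat bundles}
Fix $\Pi'$ and $Y$ as in \S\ref{sec:hodge}. Let $\cM$ be the canonical extension of $M\otimes\CC$ and put $\cT=\lambda^{-1}\otimes(\lambda^\perp/\lambda)$. This bundle extends the tangent bundle of $Y^\circ$. Let $\pi:\cQ_Y\to Y$ be the smooth quadric bundle of null directions in $\cT$, and let $\xi$ be the dual of the tautological line in $\pi^*\cT$. The dual of $\cT$ is the smallest Hodge subbundle of $\wedge^2\cM$, so $\xi$ is nef by (H2).

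By (H1) the total Segre class of $\lambda^\perp/\lambda$ is $1-\lambda^2$. The hyperplane class of its projectivization is $\xi-\lambda$, and $\cQ_Y$ represents twice this class. Therefore
\[
\pi_*\xi^m=2\left[\binom m{n-2}-\binom mn\right]\lambda^{m-n+2}.
\]
The coefficient is positive for $m=2n-3$ and zero for $m=2n-2=\dim\cQ_Y$. We define
\[
\deg\cF=\frac{c_1(\cF)\cdot\xi^{2n-3}}{\pi^*\lambda\cdot\xi^{2n-3}}
\]
for a coherent sheaf $\cF$ on $\cQ_Y$. Then
\begin{equation}\label{eq:deg}
\deg\xi=0,\qquad \deg\pi^*D=(D\cdot\lambda^{n-1})/\lambda^n\quad\text{for every divisor $D$ on $Y$}.
\end{equation}
The curve class $\xi^{2n-3}$ is movable. Hence torsion-free sheaves have Harder--Narasimhan filtrations for the slope $\mu=\deg/\operatorname{rank}$, and $\Hom(\cF,\cG)=0$ whenever $\mu_{\min}(\cF)>\mu_{\max}(\cG)$ (see \cite{GKP16}).

\begin{proposition}\label{prop:slopes}
Let $V$ be a representation of $\Pi'$ of dimension $r$ with unipotent local monodromy. If $K'$ acts irreducibly on $V$, then every subsheaf of $\pi^*\cV$ has degree at most $r^2\delta/8$.
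\end{proposition}

\begin{proof}
Over $Y^\circ$ the tangent bundle of the foliation by null lines is $\xi^{-1}$. This foliation is algebraic, being the kernel of the second fundamental form of the tautological plane $P\subset\pi^*\cM$. So for some effective divisor $\Theta$ supported on $\Sigma$ it extends to a homomorphism
\[
\xi^{-1}(-\pi^*\Theta)\longrightarrow T_{\cQ_Y}(-\log\pi^{-1}\Sigma).
\]
Consider a component $\zeta=0$ of $\Sigma$ that dominates a component of $B$, with $h=\zeta^m$. The foliation is regular over all of $X$, and $\partial_h=(mh)^{-1}\zeta\partial_\zeta$. So we may give this component the multiplicity $m$ in $\Theta$. The other components of $\Sigma$ have images of codimension at least $2$ in $X^*$, hence degree $0$. By \eqref{eq:deg} and the projection formula, $\deg\pi^*\Theta=\delta$.

Let $\cF$ be a proper non-zero step of the Harder--Narasimhan filtration of $\pi^*\cV$. Differentiation along the null lines gives a homomorphism of coherent sheaves
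\[
\cF\otimes\xi^{-1}(-\pi^*\Theta)\longrightarrow\pi^*\cV/\cF .
\]
The minimal slope of the source is $\mu_{\min}(\cF)-\delta$. Suppose that this exceeds $\mu_{\max}(\pi^*\cV/\cF)$. Then the homomorphism is zero. Thus $\cF$ defines a $\Pi'$-equivariant meromorphic map from $\widetilde\cQ$ to a Grassmannian of $V$ which is constant along null lines. By Lemma \ref{lem:twistor} its values are $K'$-stable subspaces, contrary to the assumption.

Consecutive slopes therefore differ by at most $\delta$. Let $d(j)$, $0\leq j\leq r$, be the height of the Harder--Narasimhan polygon at rank $j$. Then $d(0)=d(r)=0$ by (H1), and the second differences of $d$ are at least $-\delta$. It follows that $d(j)\leq j(r-j)\delta/2\leq r^2\delta/8$.
\end{proof}

\subsection{Semisimple representations}

\begin{proposition}\label{prop:semisimple}
If $\delta<1/200$ and $\delta<1/(2N^6)$, then every semisimple representation $\rho:\Pi\to\GL_N(\CC)$ is standard.
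\end{proposition}

\begin{proof}
Let $G$ be the Zariski closure of $\rho(\Pi)$. By Theorem \ref{th:small} (b), its identity component $G^\circ$ is semisimple. The Lie algebra $\fk$ of the Zariski closure of $\rho(K)$ is an ideal in that of $G$. So it is a sum of simple ideals $\fk_i$, and it is a semisimple representation of $\Pi$ of dimension $r<N^2$. We show that $\fk=0$.

By Theorem \ref{th:small} (c) and (H2), the local monodromy of $\fk$ is quasi-unipotent. Choose $\Pi'$ such that $\rho(\Pi')\subset G^\circ$ and the image of $\Pi'$ in $\GL(\fk)$ is neat. Then each $\fk_i$ is a representation of $\Pi'$ with unipotent local monodromy on which $K'$ acts irreducibly. These properties are preserved by automorphisms of $\CC$.

Let $V$ be any Galois conjugate of $\fk$. It underlies a variation of Hodge structure on $X^\circ$, with Hodge filtration $F^\bullet$, graded bundle $E=\bigoplus E^j$ and Higgs field $\theta$. We apply Proposition \ref{prop:slopes} to the conjugates of the $\fk_i$ and add the bounds. This gives $\deg\pi^*F^j\leq r^2\delta/8$ for all $j$. The curvature of $E$ is $R_{u\bar u}=[\theta_u^*,\theta_u]$. Taking its trace on $\bigoplus_{i\geq j}E^i$ and using (H2) and \eqref{eq:deg}, we find
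\[
\int\big|\theta|_{E^j}\big|^2=n\deg\pi^*F^j .
\]
At most $r$ of the $E^j$ are non-zero, so $\int\abs\theta^2\leq nr^3\delta/8$.

Suppose that $\theta\neq0$. We check the hypotheses of Proposition \ref{prop:key} for $\cE=\End E$ and $\alpha=\theta$. The Schwarz lemma for period maps, applied to balls in $\cD\setminus\cH$, shows that locally $\abs\theta=O(1/\operatorname{dist}(\cdot,\cH))$. Since $\abs\theta^2$ is also integrable, it is tame. Condition (ii) holds with $e=0$. The operators $\theta_u$ commute with each other, so on $\End E$ we have
\[
\latt{R_{u\bar u}\theta_v,\theta_v}=-\abs{[\theta_u^*,\theta_v]}^2\geq-4\abs{\theta_u}^2\abs{\theta_v}^2
\]
for all tangent vectors $u,v$. Thus (iii) holds with $\sigma=4\abs\theta^2$. We obtain
\[
1\leq140\,\delta+\tfrac12r^3\delta<\tfrac7{10}+\tfrac14,
\]
which is false. Hence $\theta=0$ and $V$ is unitary.

The representation $\fk$ is integral and all its conjugates are unitary, so it has finite image. As $\fk$ is semisimple, this forces $\fk=0$. Therefore $\rho(K)$ is finite. By Selberg's lemma $\rho(\Pi)$ has a torsion-free subgroup of finite index. On its preimage, $\rho$ factors through a finite index subgroup of $\Gamma$. Margulis' theorem now shows that $\rho$ is standard.
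\end{proof}

\subsection{Extensions}
The following vanishing theorem needs no bound on the dimension.

\begin{proposition}\label{prop:H1}
Let $\delta<1/200$. Let $\Pi'<\Pi$ be a finite index subgroup whose image in $\Gamma$ lifts to $\Spin(M\otimes\QQ)$. Then $H^1(\Pi',W)=0$ for every algebraic representation $W$ of $\Spin(M\otimes\CC)$.
\end{proposition}

\begin{proof}
We replace $\Gamma$ by the image of $\Pi'$. The trivial representation is covered by Theorem \ref{th:small} (b). So we may assume that $W$ is the complexification of a non-trivial irreducible representation over $\QQ$. It defines a homogeneous polarizable $\ZZ$-variation of Hodge structure on $X$ of weight $0$ or $1$.

\smallskip\noindent\textbf{(1) A negative quotient.}
A point $(x,v)$ determines a bidisc, and hence a homomorphism from $\SL_2\times\SL_2$ to the spin group. Let $H_1,H_2$ be the Cartan elements of the two factors at $x$, with eigenvalue $1$ on the Hodge lines of their standard representations. Then $H_1+H_2$ acts on $W^{i,j}$ by $i-j$, so $F^1W$ is the sum of its positive eigenspaces. The isotropic plane $P$ of $(x,v)$ is the eigenspace of $H_2$ on $M\otimes\CC$ with eigenvalue $1$. Let $\fn_P$ be the nilradical of the Lie algebra of the stabilizer of $P$. The subspaces $\fn_PW$ form a holomorphic subbundle on $\cQ$ which is constant along null lines. Let $\cG$ be the quotient bundle, with the Hodge metric.

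In an irreducible summand of $W$, the quotient $\cG$ is the lowest eigenspace of $H_2$, with eigenvalue $-k\leq-1$. The elements $H_1$ and $H_2$ are conjugate since $n\geq3$, so the eigenvalues of $H_1$ on this summand are at most $k$. Hence
\begin{equation}\label{eq:F1}
F^1W\subset\fn_PW .
\end{equation}
On the bidisc, $W$ is a sum of variations $\Sym^a\boxtimes\Sym^b$. Thus on a Mok leaf $\cG$ is an orthogonal sum of line bundles $\lambda^{-k}$ with $k\geq1$, and $R_{w\bar w}\leq-1$ on $\cG$.

\smallskip\noindent\textbf{(2) The section attached to a class.}
By \cite{Sai90}, $H^1(Y^\circ,W)$ has a mixed Hodge structure with weights at least $1$, and its Hodge filtration is induced by that of the logarithmic de Rham complex of $\cW$. Suppose that this group is non-zero. By Hodge symmetry there is a class $c\neq0$ in $F^1$. Let $0\to W\to W'\to\CC\to0$ be the corresponding extension. We represent $c$ by a \v Cech cocycle in $F^1$ of the complex, on a finite open cover of $Y$. This gives local holomorphic lifts $\varepsilon_a$ of $1$ to $W'$ such that $\varepsilon_a-\varepsilon_b\in F^1\cW$ and $\nabla\varepsilon_a\in\Omega_Y^1(\log\Sigma)\otimes\cW$.

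Since $\fn_PW$ is constant along null lines, \eqref{eq:F1} shows that
\[
s=\nabla_v\varepsilon_a \bmod \fn_PW
\]
does not depend on $a$. It is a holomorphic section of $\cG\otimes\xi$ over $Y^\circ$. Let $y$ be the sum of $\abs s^2$ over the sheets of $Y^\circ\to X^\circ$. The bundle $\cG\otimes\xi$ is defined on all of $\cQ$, and $hs$ is bounded over general points of $B$. The first half of the proof of Lemma \ref{lem:tame}, carried out on $\cQ$, shows that $\abs h^2y$ is locally bounded. Its second half and (H2), applied to the forms $\nabla\varepsilon_a$, show that $\log(1+y)$ is integrable. So $y$ is tame. By Lemma \ref{lem:leaf} and \eqref{eq:FS},
\[
\int\frac{ty}{1+ty}\leq\delta<1\qquad\text{for all }t>0.
\]
Letting $t\to\infty$, we conclude that $s=0$.

\smallskip\noindent\textbf{(3) Conclusion.}
The subspace $\CC\varepsilon_a+\fn_PW$ of $W'$ does not depend on $a$. Since $s=0$, it is constant along null lines. By Lemma \ref{lem:twistor} it is stable under $K'$. The group $K'$ acts trivially on $W$, so $c(k)\in\fn_PW$ for all $k\in K'$ and all $P$. The intersection of the spaces $\fn_PW$ is a subrepresentation $W_0$. Being a direct summand, it satisfies $W_0=\fn_PW_0$, and hence it is zero. Thus $c$ comes from $H^1(\Gamma,W)$. This group vanishes by Margulis' theorem, a contradiction.
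\end{proof}

\begin{proof}[Proof of Theorem \ref{th:small} {\rm (d)}]
By Proposition \ref{prop:semisimple}, the semisimplification of $\rho:\Pi\to\GL_N(\CC)$ is standard. On a suitable $\Pi'$, the composition factors of $\rho$ are therefore algebraic representations of the spin group. By Proposition \ref{prop:H1} all extensions between them split. Hence $\rho|_{\Pi'}$ is isomorphic to its semisimplification, and $\rho$ is standard.
\end{proof}

\section{Application: reflective divisors and moduli of K3 surfaces}\label{sec:app}
The degree of the reflective divisor is controlled by known volume estimates.

\begin{theorem}[Ma; Li--Wang]\label{th:volume}
Let $a>0$. Up to scaling, only finitely many lattices $M$ of signature $(2,n)$ with $n\geq3$ satisfy $\delta(\cH_M)>a$.
\end{theorem}

\begin{proof}
We may take $a$ rational. Let $B_M$ be the branch divisor of $\cD\to\Orth^+(M)\backslash\cD$. The pull-back of $B_M/2$ is $\cH_M$. By \cite[Theorem 1.5]{Ma18}, the divisor $a\lambda-B_M/2$ is big for all but finitely many lattices with $n\geq4$, up to scaling. For these lattices $\delta(\cH_M)\leq a$. For $n=3$ we use \cite[(1.4)]{LW26}. It states that $2\delta(\cH_M)\leq C_nD(M)^{-1/4}$ for a primitive integral lattice $M$, where $D(M)$ is the exponent of the discriminant group and $C_n$ depends only on $n$. Only finitely many lattices of a given rank have bounded exponent.
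\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} and Corollary \ref{cor:uniform}]
A representation of $\Pi_M$ is standard if its restriction to the preimage of a neat subgroup of finite index is standard. Both statements now follow from Theorems \ref{th:small} and \ref{th:volume}.
\end{proof}

Let $T_d=2U\oplus2E_8(-1)\oplus\latt{-2d}$. The moduli orbifold $\cF_{2d}^\circ$ of K3 surfaces with a primitive ample class of degree $2d$ is the quotient, by the stable orthogonal group of $T_d$, of the complement of the mirrors of the $(-2)$-vectors. Wang \cite{Wan19} proved that $T_d$ has no reflective modular form for $d\geq3$. The lattices $T_d$ are pairwise non-similar, so Theorems \ref{th:small} and \ref{th:volume} give the following counterpart in higher rank.

\begin{corollary}
Let $N\geq1$. For all sufficiently large $d$, every local system of rank at most $N$ on $\cF_{2d}^\circ$ is standard. In particular, consider a smooth projective family over $\cF_{2d}^\circ$ whose fibres have $b_i\leq N$. Its monodromy on $H^i$ around the discriminant has finite order, and the whole monodromy group is finite if $b_i\leq20$.
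\end{corollary}

The last claim holds because a non-trivial algebraic representation of $\Spin_{21}(\CC)$ has dimension at least $21$.

\section{Further remarks and open questions}\label{sec:open}

\begin{remark}
Theorem \ref{th:small} (d) is a lower bound for conductors. If a non-standard local system of rank $N$ is defined on a Zariski open subset of $X$, then the divisor along which it is ramified has degree at least $\min(1/200,\,1/(2N^6))$. This bound is independent of $n$, $M$ and $\Gamma$.
\end{remark}

\begin{remark}
We have not tried to optimize the constant $1/200$. It cannot be replaced by a number larger than $1/2$, because there are reflective modular forms of weight $1/2$ in signature $(2,3)$ \cite{GN98}.
\end{remark}

Our method leaves two questions open.
\begin{enumerate}
\item Can the finite set in Theorem \ref{th:main} be chosen independently of $N$? The dimension enters only through Proposition \ref{prop:slopes}. In very large rank the slopes could fill a long interval in steps smaller than $\delta$, and we cannot exclude this.
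\item Which lattices are exceptional? In particular, if $\Pi_M$ has a non-standard representation, must there be a non-constant meromorphic modular form with divisor supported on $\cH_M$?
\end{enumerate}

\end{document}
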